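\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Ss}{{\bf S}}
\newcommand{\lw}{{\bf l}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}

\title{The Poisson boundary of a locally discrete group of circle diffeomorphisms without moment conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the Poisson boundary of a non elementary locally discrete group of analytic circle diffeomorphisms, for every generating measure of finite entropy. We do the same for finitely generated groups of class $C^r$, $r>2$.
\end{abstract}

\section{Introduction}

Let $G$ be a countable group of orientation preserving homeomorphisms of the circle $\Ss^1={\bf R}/{\bf Z}$. We assume that $G$ is \textit{non elementary}, meaning that it leaves no probability measure invariant. It then has a unique minimal closed invariant set $\Lambda$, its \textit{limit set}. We ask when the circle records the whole asymptotic behaviour of a random walk on $G$.

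For $l\in\{0,1,2,\dots,\infty,\omega\}$, call $G$ \textit{$C^l$-locally discrete} if, on any closed interval $I$ whose interior meets $\Lambda$, no sequence in $G\setminus\{\id\}$ converges to the identity in the $C^l$-topology. For $l=\omega$, convergence means uniform convergence on a fixed complex neighborhood of $I$. This is Deroin's strong local discreteness, in the form in which it is used in~\cite{D}. The condition weakens as $l$ grows. A group of class $C^r$, with $r\in(1,\infty]\cup\{\omega\}$, is called \textit{locally discrete} if it is $C^{\lfloor r\rfloor}$-locally discrete, where $\lfloor r\rfloor=r$ for $r=\infty,\omega$.

Deroin~\cite{D} proved that a finite quotient of the circle is the Poisson boundary of a locally discrete group of class $C^{1+\tau}$, $C^2$, $C^3$ or $C^\omega$. He assumes finite entropy, and the integrability of the corresponding norm of $\log g'$ or of its derivatives. He, Jiao and Xu~\cite{HJX1} prove the underlying equality of entropies for finitely supported measures on $C^1$-locally discrete groups. Unlike us, they do not ask the support to generate a group as a semi-group. For Fuchsian groups, moment conditions were removed by Chawla, Forghani, Frisch and Tiozzo~\cite{CFFT}. Their theorem identifies the Poisson boundary of any hyperbolic group with its Gromov boundary, of which the circle could a priori be a proper quotient. Some discreteness is needed, as Thompson's group $T$ shows~\cite{GKS}.

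We remove the moment conditions for all analytic groups, and for all finitely generated groups of class $C^r$ with $r>2$. In the remaining cases we replace them by a logarithmic moment.

Like Deroin and Ledrappier~\cite{L}, we use the entropy criterion and the pigeonhole principle. Without moments, however, the distortion of the random compositions cannot be estimated step by step. We first give an argument that involves no derivatives, but needs discreteness in the $C^0$-topology. We then show that a finitely generated locally discrete group has this stronger property. The reason is that two hyperbolic fixed points define a barrier in the Cayley graph, and that distortion stays bounded along every path which avoids it. Infinitely generated analytic groups are handled by counting branch points in trees.

\subsection{The circle as a boundary}

Let $\mu$ be a probability measure on $G$ whose support generates $G$ as a semi-group. We recall some facts from~\cite{DKN07,Gh}, see also~\cite[\S1.1]{D}. There is a unique stationary measure $\nu$ on $\Ss^1$. It is quasi-invariant, has no atoms, and has support $\Lambda$. The map $\sigma(x)=\nu([0,x])$ sends $\nu$ to the Lebesgue measure and semi-conjugates $G$ to an action with dense orbits, which we call the \textit{minimal action}. The latter is a finite cover of an action on a circle $\Ss$ in which every proper closed arc has arbitrarily short images. We write $\pi:\Ss^1\to\Ss$ for the resulting equivariant map. The space $(\Ss,\pi_*\nu)$ is a $(G,\mu)$-boundary.

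\subsection{Statement of the results}

\begin{theorem}\label{T:main}
Let $G$ be a countable non elementary group of orientation preserving circle homeomorphisms. Let $\mu$ be a probability measure of finite entropy whose support generates $G$ as a semi-group. Then $(\Ss,\pi_*\nu)$ is the Poisson boundary of $(G,\mu)$ in each of the following cases:
\begin{enumerate}
\item the minimal action is $C^0$-locally discrete;
\item $G$ is of class $C^r$ with $1<r<\infty$, is locally discrete, and
\[\int\log^+\|\log g'\|_{C^{r-1}}\,d\mu(g)<\infty;\]
\item $G$ is finitely generated, of class $C^r$ with $r>2$, and locally discrete;
\item $G$ is analytic and locally discrete.
\end{enumerate}
\end{theorem}

Write $Lg=g''/g'$ and $Sg=(Lg)'-\frac12(Lg)^2$. Looking at a maximum of $|Lg|$ gives $|Lg|_\infty^2\le2|Sg|_\infty$. Hence the second and fourth parts contain the four cases of~\cite[Theorem 1.1]{D}. They also answer the first question of that paper, which asks for a statement in every class $C^k$. Finite entropy cannot be dropped: apply the example of Chawla and Frisch~\cite{CF} to a Schottky group.

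The third part follows from the first and from the next result.

\begin{theorem}\label{T:structure}
Let $G$ be a finitely generated, non elementary, locally discrete group of class $C^r$, with $r>2$.
\begin{enumerate}
\item The minimal action is $C^0$-locally discrete. In particular, $G$ is $C^l$-locally discrete for every $l\le r$.
\item If $G$ has one end, then its action on $\Ss$ has finite kernel, and its image is topologically conjugate to a cocompact Fuchsian group.
\end{enumerate}
\end{theorem}

The first assertion gives the equivalence hoped for in the footnote to the second question of~\cite{D}. The second one settles the ``Missing Piece'' conjecture of~\cite{AFK}. This yields the analytic case of the ergodicity conjecture of Ghys and Sullivan.

\begin{corollary}\label{C:ergodic}
A finitely generated group of analytic circle diffeomorphisms which acts minimally is ergodic for the Lebesgue measure.
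\end{corollary}

\section{Entropy criterion}\label{S:entropy}

Let $g_1,g_2,\dots$ be independent with law $\mu$, and $\lw_n=g_n\cdots g_1$. Define $D(g,x)$ by $\nu(gE)=\int_ED(g,x)\,d\nu(x)$. Since $\nu$ is stationary for each $\mu^{*n}$,
\begin{equation}\label{eq:lower}
D(g,\cdot)\ge c(g):=\sup_n\mu^{*n}(g)>0.
\end{equation}
As $\mu$ has finite entropy and $\int D(g,x)\,d\nu(x)=1$, the function $\log D$ is integrable. Put
\[h_\nu=-\iint\log D(g,x)\,d\mu(g)\,d\nu(x).\]
This number is positive because $\nu$ is not invariant. It is the boundary entropy of $(\Ss,\pi_*\nu)$, see~\cite[\S2]{D}. By~\cite{Der,KV}, it is at most the asymptotic entropy $h(G,\mu)$, with equality exactly when $(\Ss,\pi_*\nu)$ is the Poisson boundary. By the Shannon theorem for random walks, it therefore suffices to find a constant $C$ and, for every $\varepsilon>0$, sets $E_n\subset G$ such that
\begin{equation}\label{eq:criterion}
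\liminf_n\mu^{*n}(E_n)>0,\qquad\limsup_n\tfrac1n\log\#E_n\le h_\nu+C\varepsilon.
\end{equation}

The skew product over the shift is ergodic, since $\nu$ is the only stationary measure. So $\frac1n\log D(\lw_n,x)\to-h_\nu$ almost surely, for $\nu$-almost every $x$. Let $W_n(\varepsilon,c)$ be the set of $w\in G$ such that $D(w,\cdot)\ge e^{-(h_\nu+\varepsilon)n}$ outside a set of $\nu$-measure at most $c$. Then $\mu^{*n}(W_n(\varepsilon,c))\to1$ for all $\varepsilon,c>0$. For $w\in W_n(\varepsilon,c)$ and any Borel function $\varphi:\Ss^1\to[0,1]$,
\begin{equation}\label{eq:typical}
\int\varphi(x)D(w,x)\,d\nu(x)\ge e^{-(h_\nu+\varepsilon)n}\Big(\int\varphi\,d\nu-c\Big).
\end{equation}

We also need a bound in the other direction. The argument goes back to Ledrappier~\cite{L}, see also Malicet~\cite{M}.

\begin{lemma}\label{L:contraction}
There is a closed interval $I$ with $\nu(I)>0$ such that, with positive probability, $\limsup_n\frac1n\log\nu(\lw_nI)\le-h_\nu$.
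\end{lemma}

\begin{proof}
Work with the minimal action, so that $\nu$ is the Lebesgue measure. Let $D_\delta(g,x)$ be the supremum of $|gE|/|E|$ over intervals $E\ni x$ with $0<|E|\le\delta$. By the maximal inequality, $\int\log^+D_\delta(g,x)\,dx$ is bounded independently of $g$. By Lebesgue's theorem, $D_\delta$ decreases to $D$ almost everywhere as $\delta\to0$. Hence $h_\delta:=-\iint\log D_\delta$ increases to $h_\nu$. The ergodic theorem gives, almost surely and for almost every $x$,
\begin{equation}\label{eq:birkhoff}
\frac1n\sum_{j<n}\log D_\delta(g_{j+1},\lw_jx)\to-h_\delta\quad\text{for }\delta=1,\tfrac12,\tfrac13,\dots
\end{equation}
Fix $\delta$ with $h_\delta>0$. The products $\prod_{j<n}D_\delta(g_{j+1},\lw_jx)$ tend to $0$, and so have a bound $M\ge1$. If $x\in I$ and $|I|\le\delta/M$, induction shows that $|\lw_nI|$ is at most $|I|$ times the $n$-th product. Thus for some interval $I$ with rational endpoints, $|\lw_nI|\to0$ with positive probability.

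On this event, choose $x\in I$ satisfying~\eqref{eq:birkhoff}. For every $\delta$ and all large $n$, we have $|\lw_{n+1}I|\le D_\delta(g_{n+1},\lw_nx)|\lw_nI|$. So the upper limit is at most $-h_\delta$. Let $\delta\to0$.
\end{proof}

\section{Counting configurations: proof of the first part of the theorem}

We work with the minimal action. Let $I$ be given by lemma~\ref{L:contraction}. Take a subdivision $x_0<\dots<x_k$ of $I$, and consider the condition
\begin{equation}\label{eq:subdivision}
g(x_i)\in(x_{i-1},x_{i+1})\quad\text{for }0<i<k.
\end{equation}
When the mesh is small, this forces $g$ to be uniformly close to the identity on the middle half of $I$. By local discreteness, we may fix the subdivision so that only $g=\id$ satisfies~\eqref{eq:subdivision}. Let $2c$ be the smallest of the lengths $x_{i+1}-x_i$.

Given $\varepsilon>0$, let $E_n$ be the set of $w\in W_n(\varepsilon,c)$ such that $|wI|\le e^{-(h_\nu-\varepsilon)n}$. Then $\liminf\mu^{*n}(E_n)>0$. By~\eqref{eq:typical}, for $w\in E_n$ every arc $w[x_i,x_{i+1}]$ has length at least $t=ce^{-(h_\nu+\varepsilon)n}$.

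Cut the circle into $\lceil1/t\rceil$ equal half-open cells. If $w,\tilde w\in E_n$ send each $x_i$ to the same cell, then $w^{-1}\tilde w$ satisfies~\eqref{eq:subdivision}, so $w=\tilde w$. There are at most $2/t$ choices for the cell of $w(x_0)$. Once it is chosen, there are $O(e^{2\varepsilon n})$ choices for each of the other $k$ cells. Therefore
\[\limsup_n\tfrac1n\log\#E_n\le h_\nu+(2k+1)\varepsilon.\]
Since $k$ does not depend on $\varepsilon$, this is~\eqref{eq:criterion}.

\section{Affine distortion: proof of the second part of the theorem}

Let $G$ be locally discrete of class $C^r$. By compactness, it has a finitely generated non elementary subgroup. So some element has an attracting hyperbolic fixed point in $\Lambda$, see~\cite[Th\'eor\`eme F]{DKN07}. By minimality such points are dense in $\Lambda$. Near each of them, the element is linear in a coordinate of class $C^r$ (see the references in~\cite{D}).

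The case $r=\infty$ reduces to finite $r$. Indeed, let $I_0$ be a linearization interval. A diagonal argument gives $k\ge3$ such that no sequence in $G\setminus\{\id\}$ tends to the identity in the $C^k$-topology on $I_0$. Every open interval meeting $\Lambda$ contains an image of $I_0$, so $G$ is $C^k$-locally discrete. From now on $r\ne\infty$.

For a closed interval $T$ and $K>0$, let $\cA(T,K)$ be the set of $h\in G$ satisfying the following condition:
\begin{itemize}
\item if $r<2$, the $(r-1)$-H\"older constant of $\log h'$ on $T$ is at most $K$;
\item if $2\le r<\infty$, then $|(Lh)^{(j)}|\le K$ on $T$ for $0\le j\le\lfloor r\rfloor-2$;
\item if $r=\omega$, then $h$ extends holomorphically to the $1/K$-neighborhood of $T$, with $h'\ne0$ and $|Lh|\le K$.
\end{itemize}
The next lemma is a counting form of the renormalization argument of~\cite{D}; compare~\cite{HJX2}.

\begin{lemma}\label{L:overlap}
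Suppose that the interior of $T$ meets $\Lambda$. There is $C=C(T,K)$ such that, for all $t>0$ and $x\in\Ss^1$, at most $C$ elements $h\in\cA(T,K)$ satisfy $x\in hT$ and $t\le|hT|\le2t$. In particular, at most $C/t$ elements of $\cA(T,K)$ satisfy $t\le|hT|\le2t$.
\end{lemma}

\begin{proof}
Suppose that for some $t_n,x_n$ there are $n$ such elements. Let $p$ be an attracting hyperbolic fixed point of $\ell\in G$, lying in $\Lambda$ and in the interior of $T$. The pairs $\big((h(p)-x_n)/t_n,\ h'(p)/t_n\big)$ lie in a fixed compact subset of ${\bf R}\times(0,\infty)$. So we can choose $h_n\ne\tilde h_n$ among these elements whose pairs differ by $o(1)$.

The maps $F_n=\tilde h_n^{-1}h_n$ satisfy $F_n(p)\to p$ and $F_n'(p)\to1$. On a fixed neighborhood of $p$, they are bounded in the $C^r$ norm if $r<2$, in the $C^{\lfloor r\rfloor}$ norm if $2\le r<\infty$, and as holomorphic maps if $r=\omega$. In a coordinate where $\ell(y)=\alpha y$, the element $\ell^{-j}F_n\ell^j$ is
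\[y\mapsto\alpha^{-j}F_n(\alpha^jy).\]
Let $j=j_n$ tend to infinity so slowly that $\alpha^{-j_n}F_n(0)\to0$. These nontrivial elements then converge to the identity near $p$ in the $C^{\lfloor r\rfloor}$-topology, a contradiction. The last assertion follows by integrating in $x$.
\end{proof}

We now prove the second part of theorem~\ref{T:main}. If $r>2$, we replace $r$ by $\lfloor r\rfloor$. Write $\|g\|=\|\log g'\|_{C^{r-1}}$. By the Borel--Cantelli lemma, almost surely $\|g_n\|\le e^{o(n)}$.

Malicet's theorem~\cite[Theorem A]{M}, which needs no moment condition, provides $q<1$ with the following property: each point almost surely has a neighborhood whose image by $\lw_n$ has diameter at most $q^n$ for all $n$. Applying it at a point of $\Lambda$, we get an interval $T$, whose interior meets $\Lambda$, such that $|\lw_nT|=O(q^n)$ with positive probability.

On this event, the oscillation of $\log\lw_n'$ on $T$ is at most
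\[\sum_j\|g_{j+1}\|\,|\lw_jT|^{\min(1,r-1)}<\infty.\]
So $\lw_n'=O(q^n)$ on $T$. Now use
\[\log\lw_n'=\sum_{j<n}\log g_{j+1}'\circ\lw_j,\qquad L\lw_n=\sum_{j<n}(Lg_{j+1}\circ\lw_j)\,\lw_j'.\]
For $r<2$, the first formula bounds the H\"older constant of $\log\lw_n'$. For $r\ge2$, induction on $i\le r-2$ shows that the $i$-th derivative of the $j$-th term of the second formula is $O(\|g_{j+1}\|q^j)$. Hence there is $K$ such that, with positive probability, $\lw_n\in\cA(T,K)$ for all $n$. Moreover,
\[|\lw_nT|\ge|T|\exp\Big(-\sum_{j\le n}\|g_j\|\Big)\ge\exp(-e^{o(n)}).\]

Let $c=\nu(T)/2$. Let $E_n$ be the set of $w\in W_n(\varepsilon,c)\cap\cA(T,K)$ with $|wT|\ge\exp(-e^{\varepsilon n})$. Then $\liminf\mu^{*n}(E_n)>0$. The lengths $|wT|$ occupy $O(e^{\varepsilon n})$ dyadic scales. So~\eqref{eq:typical} and lemma~\ref{L:overlap} give
\[c\,e^{-(h_\nu+\varepsilon)n}\,\#E_n\le\sum_{w\in E_n}\nu(wT)=O(e^{\varepsilon n}).\]
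This proves~\eqref{eq:criterion}.

\section{Projective distortion: proof of the third part of the theorem}

In this section we prove theorem~\ref{T:structure}. Fix a finite symmetric generating set. In the Cayley graph, we join $h$ to $sh$ for each generator $s$, so that right multiplications are automorphisms. Let $\nu$ be the stationary measure of any generating measure. Put $\tau=r-2$ if $r<3$, and $\tau=1$ otherwise.

Let $J=(p,q)$ be an interval with distinct endpoints, and let $\rho(x)$ be the distance from $x\in J$ to the complement of $J$. We denote by $\cM_J(A)$ the set of $h\in G$ for which there is a path $\id=h_0,\dots,h_n=h$ with
\begin{equation}\label{eq:cost}
\sum_{i<n}\big(\rho(x)h_i'(x)\big)^{1+\tau}\le A\quad\text{for all }x\in J.
\end{equation}
Summing Schwarzian derivatives along the Cayley graph is an idea of Filimonov and Kleptsyn~\cite{FK}, also used in~\cite{AFK}. We combine it with a version of the Koebe principle of one-dimensional dynamics~\cite{MS}.

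\begin{lemma}\label{L:koebe}
For each $A$ there is $K$ such that every $h\in\cM_J(A)$ has the following property. If $r$ is finite, then $\rho^{j+1}|(Lh)^{(j)}|\le K$ on $J$ for $0\le j\le\lfloor r\rfloor-2$. If $r=\omega$, then for each $x\in J$ the map $h$ extends to the disc of center $x$ and radius $\rho(x)/K$, with $h'\ne0$ and $\rho(x)|Lh|\le K$.
\end{lemma}

\begin{proof}
Take a path as in~\eqref{eq:cost}, with $h_{i+1}=s_ih_i$. Both $\rho h_i'$, for $i<n$, and $\sum_{i<n}(\rho h_i')^2$ are bounded in terms of $A$.

We first bound $Lh_i$ on $J$. Consider the integrated Schwarzian derivative
\[\Sigma_h(x,y)=Lh(y)-Lh(x)-\frac12\int_x^y(Lh)^2.\]
With $\phi=Ls\circ h$, the relation $L(sh)=\phi h'+Lh$ gives
\begin{equation}\label{eq:sigma}
(\Sigma_{sh}-\Sigma_h)(x,y)=(\phi(y)-\phi(x))h'(y)-\int_x^y(\phi-\phi(x))h''-\frac12\int_x^y(\phi h')^2.
\end{equation}
Let $K_0\ge10$, and suppose that $\rho|Lh_j|\le K_0$ on $J$ for all $j<i$. Fix $x\in J$, write $\rho=\rho(x)$, and let $|y-x|\le5\rho/K_0$. The integral of $|Lh_j|$ between $x$ and $y$ is at most $10$. So on this segment $h_j'$ and $\int|h_j''|$ are bounded by an absolute constant times $h_j'(x)$. Since $Ls$ is $\tau$-H\"older, \eqref{eq:sigma} applied to $h_j$ is at most
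\[\frac C\rho\Big((\rho h_j'(x))^{1+\tau}+(\rho h_j'(x))^2\Big)\]
in absolute value. Summing over $j<i$ gives $|\Sigma_{h_i}(x,y)|\le C_1/\rho$, where $C_1$ does not depend on $K_0$. Choose $K_0\ge2C_1$.

If $Lh_i(x)>K_0/\rho$, then for $x\le y\le x+5\rho/K_0$ we get
\[Lh_i(y)\ge u(y):=\frac{K_0}{2\rho}+\frac12\int_x^y(Lh_i)^2.\]
Then $u'\ge u^2/2$, so $u$ becomes infinite at or before $x+4\rho/K_0$. This is impossible. The case $Lh_i(x)<-K_0/\rho$ is excluded in the same way, by moving to the left. By induction, $\rho|Lh_i|\le K_0$ on $J$ for all $i\le n$.

For $r\ge3$, we have
\begin{equation}\label{eq:schwarz}
Sh_i=\sum_{j<i}(Ss_j\circ h_j)(h_j')^2,\qquad(Lh_i)'=Sh_i+\tfrac12(Lh_i)^2.
\end{equation}
Suppose that the required bounds hold up to order $m$ for all maps of the path, with $m\le\lfloor r\rfloor-3$. The $m$-th derivative of the $j$-th term of the sum is then $O(\rho^{-m}(h_j')^2)$. So $(Sh_i)^{(m)}=O(\rho^{-m-2})$, and the second formula gives the bound of order $m+1$.

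For $r=\omega$, let $\Delta$ be the disc of center $x$ and radius $\beta\rho(x)$, with $\beta$ small. Suppose that the $h_j$ with $j<i$ extend to $\Delta$, with $h_j'\ne0$ and $\rho(x)|Lh_j|\le2K_0$. Then $|h_j'|\le2h_j'(x)$ on $\Delta$. So $h_j(\Delta)$ lies in a thin annulus, on which the generators are holomorphic with nonzero derivative and bounded Schwarzian. Thus $h_i$ extends to $\Delta$, and $\rho(x)^2|Sh_i|\le C_2$ there, with $C_2$ independent of $\beta$. Integrating the second formula of~\eqref{eq:schwarz} along radii shows that $\rho(x)|Lh_i|$ cannot reach $2K_0$, provided $\beta(C_2+2K_0^2)<K_0$. This completes the induction.
\end{proof}

Call $J=(p,q)$ \textit{admissible} if $p$ and $q$ are attracting hyperbolic fixed points of elements $\ell_p,\ell_q\in G$, and $J\cap\Lambda$ accumulates at both endpoints. We then put $\cR_J=\{\ell_p^{-j},\ell_q^{-j}:j\ge0\}$. The following lemma is the key step.

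\begin{lemma}\label{L:barrier}
Let $J$ be admissible and $A>0$. There are a finite set $F\subset G$, a number $\eta>0$ and a set $B\subset F\cR_J$ such that:
\begin{enumerate}
\item $\nu(hJ)\ge\eta$ for all $h\in B$;
\item any element joined to $\cM_J(A)$ by a path avoiding $B$ belongs to $\cM_J(A+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\cM=\cM_J(A+1)$. Choose closed intervals $T_p,T_q\subset J$ whose interiors meet $\Lambda$, in small linearization neighborhoods of $p$ and $q$. The intervals $\ell_p^jT_p$ and $\ell_q^jT_q$, for $j\ge0$, have bounded diameter in the metric $|dx|/\rho$. Every $x\in J$ lies at bounded distance from one of them, which we denote by $uT$, with $u^{-1}\in\cR_J$ and $T\in\{T_p,T_q\}$.

By linearization, the maps $u$ belong to a fixed $\cA(T,K_1)$, and $u'$ is comparable to $\rho\circ u$ on $T$. By lemma~\ref{L:koebe}, $\log(\rho h')$ is uniformly Lipschitz in the metric $|dx|/\rho$ for $h\in\cM$. That lemma and the chain rule now give constants $K_2,C$, independent of $x$, such that
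\begin{equation}\label{eq:tile}
hu\in\cA(T,K_2),\qquad C^{-1}\le\frac{|huT|}{\rho(x)h'(x)}\le C\qquad(h\in\cM).
\end{equation}
By lemma~\ref{L:overlap}, the number of $h\in\cM$ with $t\le\rho(x)h'(x)\le2t$ is $O(1/t)$, uniformly in $x$. Summing over dyadic scales,
\begin{equation}\label{eq:sum}
\sum_{h\in\cM,\ \rho(x)h'(x)\le t}\big(\rho(x)h'(x)\big)^{1+\tau}=O(t^\tau).
\end{equation}
Fix $t$ so that this sum is at most $1$ for every $x\in J$. Define
\[B=\{h\in\cM:\rho(x)h'(x)>t\text{ for some }x\in J\}.\]
If $h\in B$, then by~\eqref{eq:tile} some $f=hu$ lies in $\cA(T,K_2)$ and satisfies $|fT|\ge t/C$. By lemma~\ref{L:overlap}, such elements form a finite set $F$. So $B\subset F\cR_J$. Also $hJ\supset fT$, which gives the first assertion.

Let $h_0,\dots,h_n$ be a path avoiding $B$, with $h_0\in\cM_J(A)$. After erasing loops, its vertices are distinct. If $h_0,\dots,h_{i-1}$ belong to $\cM$, they are distinct terms of the sum~\eqref{eq:sum}, for every $x$. Appending them to the path which defines $h_0$ increases~\eqref{eq:cost} by at most $1$. So $h_i\in\cM$, and the second assertion follows by induction.
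\end{proof}

Let $\hat F$ be a ball around $\id$ containing $F$, $\ell_p^{-1}$ and $\ell_q^{-1}$. The set $\hat B=\hat F\cR_J$ is connected and contains $B$ and $\id$.

We need two more elementary facts. Suppose that $g\in G$ has a fixed point, but none in $\overline J$. Then the intervals $g^n\overline J$ have bounded overlap, and shrink to fixed points of $g$ as $n\to\pm\infty$. So $\sum_n|g^nJ|<\infty$, the $g^n$ have bounded distortion on $J$, and $\sum_n(g^n)'$ is bounded on $J$. Repeating a word for $g^{\pm1}$, we obtain
\begin{equation}\label{eq:powers}
\{g^n:n\in{\bf Z}\}\subset\cM_J(A)\quad\text{for some }A.
\end{equation}
The same estimate shows that the powers of $g$ are equicontinuous at every point not fixed by $g$. The second fact provides admissible intervals.

\begin{lemma}\label{L:elements}
Let $X^+,X^-$ be disjoint closed arcs of $\Ss$ with nonempty interiors, and let $U$ be a component of $\pi^{-1}(X^+)$. There is $\ell\in G$ with $\ell(U)\subset U$ and $\ell'<1$ on $U$, whose fixed points all lie in $\pi^{-1}(X^+\cup X^-)$. Its fixed point in $U$ is accumulated by $\Lambda$ on both sides.
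\end{lemma}

\begin{proof}
Let $Y\supset U$ be the component of the preimage of the closure of $\Ss\setminus X^-$. Let $p_0\in\Lambda$ be an attracting hyperbolic fixed point of $\ell_0\in G$. By the contraction property on $\Ss$ and minimality, some $g\in G$ maps $Y$ into a linearization interval of $p_0$. Choose $v\in G$ such that $v(p_0)\in U$ has points of $\Lambda\cap U$ on both sides. For large $j$, the element $\ell=v\ell_0^jg$ maps $Y$ into a small neighborhood of $v(p_0)$, with $\ell'<1$. In particular it maps $\Ss\setminus X^-$ into $X^+$. All the assertions follow.
\end{proof}

\begin{proof}[Proof of theorem~\ref{T:structure}, first assertion]
Let $U_0$ be an open interval meeting $\Lambda$. Lemma~\ref{L:elements} gives $\gamma_0\in G$ contracting an interval $U\subset U_0$ into itself. Choose a closed interval $U'\subset U$ whose interior meets $\Lambda$ and which contains no fixed point of $\gamma_0$. The intervals $\gamma_0^{\pm N}U'$ shrink to points $z_\pm$ as $N\to\infty$. Applying lemma~\ref{L:elements} twice, with arcs that avoid $\pi(z_\pm)$, we get an admissible interval $J\subset U'$ such that neither $\ell_p$ nor $\ell_q$ fixes $z_+$ or $z_-$.

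Choose $A$ by~\eqref{eq:powers} for $\gamma_0$, and then $B,\eta,\hat B$ by lemma~\ref{L:barrier}. The family $\hat B$ is equicontinuous at $z_\pm$. So for $\gamma=\gamma_0^N$ with $N$ large, $\nu(h\gamma^{\pm1}J)<\eta$ for all $h\in\hat B$. Thus each of $\hat B\gamma$ and $\hat B\gamma^{-1}$ is connected, is disjoint from $B$, and contains an element of $\cM_J(A)$. We claim that
\begin{equation}\label{eq:alternative}
\text{for every }g\in G,\quad g\in\cM_J(A+1)\ \text{ or }\ g\gamma\in\cM_J(A+1).
\end{equation}
Follow a path from $g$ until it first meets $\hat B\cup\hat B\gamma^{-1}$. If it ends in $\hat B\gamma^{-1}$, it joins $g$ to this set while avoiding $B$, and lemma~\ref{L:barrier} gives $g\in\cM_J(A+1)$. Otherwise it ends in $\hat B$. Its right translate by $\gamma$ then joins $g\gamma$ to $\hat B\gamma$ while avoiding $B$, so $g\gamma\in\cM_J(A+1)$.

Let $T\subset J$ be a closed interval whose interior meets $\Lambda$. By lemma~\ref{L:koebe}, $\cM_J(A+1)$ is contained in some $\cA(T,K)$. Since $\nu$ has no atoms, \eqref{eq:alternative} and lemma~\ref{L:overlap} show that only finitely many $g$ satisfy both
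\[\nu(gT)\ge\nu(T)/2\quad\text{and}\quad\nu(g\gamma T)\ge\nu(\gamma T)/2.\]
As $T$ and $\gamma T$ lie in $U_0$, only finitely many elements are close to the identity on $\sigma(U_0)$ in the minimal action. In particular, those equal to the identity there form a finite group. This group fixes a point of $\Lambda$, so it is trivial. Hence no sequence in $G\setminus\{\id\}$ converges to the identity on $\sigma(U_0)$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{T:structure}, second assertion]
Let $x_1\ne x_2$ be points of $\Ss$. Lemma~\ref{L:elements} gives admissible intervals $J_1,J_2$ such that $x_i$ is interior to $\pi(J_i)$, and such that the two elements attached to either interval have no fixed point in the closure of the other. By~\eqref{eq:powers}, there is $A$ with $\cR_{J_1}\subset\cM_{J_2}(A)$ and $\cR_{J_2}\subset\cM_{J_1}(A)$. Let $B_i$ and $\hat B_i=\hat F_i\cR_{J_i}$ be given by lemma~\ref{L:barrier} for $J_i$ and $A$.

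The length $|uJ_2|$ tends to $0$ as $u$ leaves finite subsets of $\cR_{J_1}$. So all but finitely many of the balls $\hat F_1u$, $u\in\cR_{J_1}$, are disjoint from $B_2$. The same holds with the indices exchanged. Let $Z$ be the union of the exceptional balls, a finite set.

Since $G$ has one end, all but finitely many $g$ can be joined to $\hat B_1\cup\hat B_2$ outside $Z$. Stop the path at its first point in this union, say in $\hat B_1$. That point lies in a ball $\hat F_1u$ disjoint from $B_2$. So $g$ is joined to $u\in\cM_{J_2}(A)$ by a path avoiding $B_2$. Thus all but finitely many $g$ belong to $\cM_{J_1}(A+1)\cup\cM_{J_2}(A+1)$. By lemmas~\ref{L:koebe} and~\ref{L:overlap}, there are open arcs $X_i\ni x_i$ such that
\begin{equation}\label{eq:two}
\min(|gX_1|,|gX_2|)\to0\quad\text{as $g$ leaves finite subsets of }G.
\end{equation}

Let $(f_n)$ be a sequence of distinct elements. Along a subsequence, the probability measures $E\mapsto|f_nE|$ on $\Ss$ converge. By~\eqref{eq:two}, the support of the limit cannot contain two points, so it is a single point $x$. Along a further subsequence, $f_n$ therefore converges to a constant, locally uniformly on $\Ss\setminus\{x\}$. So the kernel of the action on $\Ss$ is finite, and the image is a discrete convergence group. Such a group is conjugate to a Fuchsian group, by the theorem of Tukia, Gabai and Casson--Jungreis~\cite{Tu,Ga,CJ}. A finitely generated Fuchsian group with one end is cocompact.
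\end{proof}

\section{The analytic case}

Write $\kappa(u,I)$ for the oscillation of $\log u'$ on $I$. Let $\Gamma$ be a finitely generated, non elementary, locally discrete analytic group, with limit set $\Lambda_\Gamma$. By theorem~\ref{T:structure}, it is $C^1$-locally discrete, so the following known results apply.
\begin{enumerate}
\item[(a)] The stabilizer of any point is trivial or infinite cyclic (Hector's lemma, see~\cite[\S2.2]{AFK}).
\item[(b)] If $\Gamma$ has infinitely many ends, it is virtually free and has property $(\star)$, see~\cite[Theorem A]{AFK}, which extends~\cite{DKN18}. Property $(\star)$ says that a point $x\in\Lambda_\Gamma$ with $g'(x)\le1$ for all $g\in\Gamma$ has nontrivial stabilizer.
\item[(c)] If $\Gamma$ has property $(\star)$, there are $\delta,K>0$ such that, for every $x\in\Lambda_\Gamma$ outside a countable set, infinitely many $u\in\Gamma$ satisfy $\kappa\big(u,(u^{-1}x-\delta,u^{-1}x+\delta)\big)\le K$. This is the expansion procedure of~\cite{DKN09}, see also~\cite[\S2.2]{HJX2}.
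\end{enumerate}
Being non amenable, $\Gamma$ has one end or infinitely many.

\begin{proof}[Proof of corollary~\ref{C:ergodic}]
If the group preserves a measure, it contains an element of irrational rotation number, which is ergodic by the Katok--Herman theorem. If it is non elementary and not $C^1$-locally discrete, ergodicity is known, see~\cite[\S2.2]{AFK}. In the remaining case it has property $(\star)$. With infinitely many ends, this is (b). With one end, theorem~\ref{T:structure} shows that the group is finitely presented with torsion of bounded order, and~\cite{FK} then gives $(\star)$. Finally, $(\star)$ implies ergodicity~\cite[Theorem A]{DKN09}.
\end{proof}

We turn to the fourth part of theorem~\ref{T:main}. By the third part, we may assume that $G$ is not finitely generated. All its non elementary subgroups are locally discrete. We use repeatedly that a finite group of orientation preserving circle homeomorphisms acts freely, and that the rotation number is injective on it.

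We claim that \textit{every finitely generated non elementary subgroup $\Gamma$ of $G$ is virtually free}. Otherwise $\Gamma$ has one end, and by (b) so does every finitely generated $\Gamma'\supset\Gamma$. By theorem~\ref{T:structure}, $\Gamma'/N'$ is cocompact Fuchsian for a finite normal subgroup $N'$. This subgroup is central, since conjugation preserves rotation numbers. So it acts freely on the finite set $\mathrm{Fix}(\ell)$, where $\ell\in\Gamma$ is a fixed element with a hyperbolic fixed point. The image of $\Gamma$ in $\Gamma'/N'$ has one end, hence is cocompact. It is isomorphic to the quotient of $\Gamma$ by its maximal finite normal subgroup, so its covolume does not depend on $\Gamma'$. Covolumes of Fuchsian groups are bounded below, so $[\Gamma':\Gamma]$ is bounded. Then $G$ is finitely generated, a contradiction.

Thus we can fix $a,b\in G$ generating a free group of rank two, with $\mathrm{Fix}(a)$ finite and nonempty. Let $\Gamma$ be any finitely generated non elementary subgroup containing them. Being virtually free, it acts on a locally finite tree $\cT$, without inversions and with finite vertex stabilizers. Let $\overline\cT$ be the compact space of vertices and ends, and let $o$ be a vertex.

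\begin{lemma}\label{L:map}
There is a measurable map $x\mapsto\psi_x$ from $\Ss^1$ to the probability measures on $\overline\cT$ such that $\psi_{gx}=g\psi_x$, for all $g\in\Gamma$ and $\nu$-almost every $x$.
\end{lemma}

\begin{proof}
By (a), the stabilizer of a component of $\Ss^1\setminus\Lambda_\Gamma$ is cyclic, so it preserves a probability measure on $\overline\cT$. This defines $\psi$ outside $\Lambda_\Gamma$, one orbit of components at a time.

Cover $\Lambda_\Gamma$ by finitely many open intervals $I_j$ which meet it and have length less than $\delta$. For each $K'$, the number of $u\in\Gamma$ with
\begin{equation}\label{eq:scale}
\kappa(u,I_j)\le K',\qquad x\in uI_j,\qquad t\le|uI_j|\le2t
\end{equation}
is bounded independently of $x$ and $t$. Indeed, the maps $(u-x)/t$ are uniformly bounded and bi-Lipschitz on $I_j$. If their number were unbounded, Ascoli's theorem would give nontrivial elements $\tilde u^{-1}u$ converging to the identity on compact subsets of $I_j$. This contradicts theorem~\ref{T:structure}.

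For $x\in\Lambda_\Gamma$ and $u\in\Gamma$, put
\[m_x^n(u)=\sum_j\big(K+1-\kappa(u,I_j)\big)^+\,{\bf 1}_{\{x\in uI_j\}}\,{\bf 1}_{\{|uI_j|\ge2^{-n}\}}.\]
The total mass of $m_x^n$ is finite. By (c), it tends to infinity with $n$ for $\nu$-almost every $x\in\Lambda_\Gamma$. For fixed $g\in\Gamma$, we have $|\kappa(gu,I_j)-\kappa(u,I_j)|\le C_g|uI_j|$, and $|guI_j|$ is comparable to $|uI_j|$. The bound on~\eqref{eq:scale} then shows that
\[\sum_u|m^n_{gx}(gu)-m^n_x(u)|\]
is bounded independently of $n$: the changes in $\kappa$ contribute a geometric series, and the cut at $2^{-n}$ affects boundedly many terms. So the normalized measures are asymptotically equivariant in total variation. Push them to $\overline\cT$ by $u\mapsto uo$, and take a weak-$*$ limit in the dual of $L^1(\nu|_{\Lambda_\Gamma};C(\overline\cT))$. As $\nu$ is quasi-invariant, the limit is equivariant.
\end{proof}

Let $\theta=\int\psi_x\,d\nu(x)$. For $g\in\Gamma$ and a Borel set $E\subset\overline\cT$,
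\begin{equation}\label{eq:theta}
\theta(gE)=\int\psi_x(E)D(g,x)\,d\nu(x)\ge c(g)\theta(E),
\end{equation}
by~\eqref{eq:lower}. Each edge cuts $\overline\cT$ into two halves. Call a vertex \textit{$t$-central} if every half containing it has $\theta$-mass at least $t$. Call it a \textit{$t$-fork} if three edges leave it towards halves of mass at least $t$.

There are at most $1/t$ vertices which are $t$-forks. To see this, take $N$ of them, together with three such edges at each, and the segments joining them. We get a finite tree with at least $N+2$ leaves. Its terminal edges cut off disjoint halves of mass at least $t$.

\begin{lemma}\label{L:fork}
There is $c>0$, depending only on $\mu$, $a$ and $b$, such that some vertex $z$ on the axis of $a$ is a $c$-fork, as are $az$ and $a^{-1}z$.
\end{lemma}

\begin{proof}
The group $\langle a,b\rangle$ is torsion free, so it acts freely on $\cT$. We first find a central vertex. If no vertex is $\frac12$-central, then from every vertex some edge leads towards a half of mass greater than $\frac12$. Following these edges, we reach an end $\zeta$ of mass at least $\frac12$. Its stabilizer in $\langle a,b\rangle$ is cyclic, so $u\zeta\ne\zeta$ for some $u\in\{a,b\}$. By~\eqref{eq:theta}, every vertex on the line from $\zeta$ to $u\zeta$ is $\frac12c(u)$-central. In all cases, there is a $c_1$-central vertex $v$, with $c_1=\frac12\min(c(a),c(b))$.

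One of $v$, $bv$, $bav$ lies off the axis of $a$. Otherwise $bv$ and $bav$ are points of the axis whose distance is the translation length of $a$. Then $bav=a^{\pm1}bv$, which contradicts freeness. Let $v_1$ be such a vertex, and $z$ its projection on the axis. By~\eqref{eq:theta}, the vertices $v_1$, $av_1$ and $a^{-1}v_1$ are $c_2$-central, with $c_2$ depending only on $\mu,a,b$. They lie in three different directions from $z$, so $z$ is a $c_2$-fork. Apply~\eqref{eq:theta} once more for $a^{\pm1}z$.
\end{proof}

Let $E_n=W_n(\varepsilon,c/2)$ and $t=\frac c2e^{-(h_\nu+\varepsilon)n}$. For $w\in E_n\cap\Gamma$, formulas~\eqref{eq:typical} and~\eqref{eq:theta} show that $waz$ and $wa^{-1}z$ are $t$-forks. The vertex $wz$ lies between them. So for at least one sign, it lies on the segment from $o$ to $wa^{\pm1}z$. This sign and the fork $wa^{\pm1}z$ determine $wz$. Hence they determine $w$ up to right multiplication by an element $f$ fixing both $z$ and $a^{\pm1}z$.

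For such $f$, the elements $f$ and $a^{\mp1}fa^{\pm1}$ belong to the finite stabilizer of $z$ and have the same rotation number. So they are equal. The group of these $f$ thus commutes with $a$, and acts freely on $\mathrm{Fix}(a)$. We conclude that
\[\#(E_n\cap\Gamma)\le\frac{2\,\#\mathrm{Fix}(a)}t=\frac{4\,\#\mathrm{Fix}(a)}c\,e^{(h_\nu+\varepsilon)n}.\]
Neither $E_n$ nor this bound depends on $\Gamma$, and every finite subset of $G$ lies in some $\Gamma$. So the same bound holds for $\#E_n$. This gives~\eqref{eq:criterion} and completes the proof of theorem~\ref{T:main}.

\section{Open questions}

\begin{enumerate}
\item Can the logarithmic moment be removed from the second part of theorem~\ref{T:main}? We have not been able to do so in two situations. For finitely generated groups of class $C^r$ with $r\le2$, the sum~\eqref{eq:sum} would have to be taken with exponent at most $1$, and our bound diverges. For infinitely generated smooth groups, we lack the analogues of (a)--(c).

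\item If a non elementary analytic group is not locally discrete, does it carry a generating measure of finite entropy for which $\Ss$ is not the Poisson boundary?
\end{enumerate}

\end{document}
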